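\documentclass[a4paper,10pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{ex}{Example}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Eq}{\mathbb{E}_{\mathbb{Q}}}
\newcommand{\Fg}{\mathcal{F}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\Vg}{\mathcal{V}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}

\title{Balancing martingales, and lacunary sequences\\ with simultaneously small discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

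\subsection*{Abstract}
Given countably many real bases $\theta>1$, Levin constructed in 1979 a single number $\xi$ for which each sequence $(\xi\theta^n)$ has discrepancy at most $N^{-1/2+o(1)}$ modulo one. We show that $O((\log N)^{12}/N)$ can be attained, which is optimal apart from the power of the logarithm. More generally, we obtain such bounds, on a set of $\xi$ of full Hausdorff dimension, for countable families of lacunary sequences whose near resonances do not accumulate at any one scale. The proofs rest on a new vector balancing theorem for martingales whose conditional covariances are random and may be decided long in advance.

\section{Introduction}

How evenly can a rapidly growing sequence $(\lambda_n)$ be spread around the circle, if we are free to multiply it by a constant $\xi$? For typical $\xi$ the points $\xi\lambda_n$ behave much like independent ones. Their discrepancy $D_N$ obeys a law of the iterated logarithm, as Philipp \cite{philipp} proved for lacunary sequences of integers and Fukuyama \cite{fukuyama} for all geometric progressions. At the other extreme, Schmidt \cite{schmidt} showed that every sequence on the circle has $D_N\geq c(\log N)/N$ infinitely often. Korobov \cite{korobov} asked where the best $\xi$ lies between these bounds when $\lambda_n=\theta^n$ for an integer $\theta$, and Levin \cite{levin99} gave a construction with $D_N=O((\log N)^2/N)$.

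That construction prescribes the digits of $\xi$ in base $\theta$. It is therefore of little help when $\theta$ is an arbitrary real number, or when one $\xi$ has to serve several bases. For a single real base, Levin \cite{levin75} obtained the bound $N^{-1/2}(\log N)^{3/2}$. For a countable set of real bases he obtained $N^{-1/2}(\log N)^2$ times an arbitrarily slowly growing function; see \cite{levin79} and the account by Alvarez and Becher \cite{alvarez_becher}. Aistleitner, Becher, Scheerer and Slaman \cite{abss} reached $O(N^{-1/2})$ for all integer bases at once, and noted that their proof adapts to computable real bases. They describe $N^{-1/2}$ as a barrier for probabilistic constructions, and record Bugeaud's question of whether the best rate for one base can be achieved in all integer bases simultaneously.

\vspace{3mm}

In this article we determine the best simultaneous rate, up to a power of $\log N$, for every countable set of real bases. No Diophantine assumption is made on the bases or on the relations between them. The argument makes little use of the geometric form of the sequences. What it needs is that no single scale should carry too many of the differences $h\lambda-h'\lambda'$, where $\lambda,\lambda'$ are terms and $h,h'$ are small integers.

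The idea is to reveal $\xi$ one scale at a time. The conditional expectations of the Weyl sums then form a vector-valued martingale, and we want a path of this martingale that stays in a narrow tube about the origin. Such paths are rare, so we change the measure in order to push the martingale inwards. The push is linear in the current position, as in the self-balancing walk of Alweiss, Liu and Sawhney \cite{als}, which is the closest precursor of our method. Their walk has steps $\pm v_j$ with the vectors $v_j$ fixed in advance. If the vectors may depend on the past then balancing is in general impossible, as is familiar from the games of Spencer \cite{spencer}.

Our problem lies between these two situations. When $h\lambda-h'\lambda'$ is very small compared with $\lambda$, the covariance of the step at scale $\lambda$ depends on a much earlier part of $\xi$. That part has already influenced the position, and its law has been altered by our own change of measure. We deal with this by two devices. First, each push is divided by the likelihood ratios of the few earlier steps that decide its covariance; this is the inverse probability weighting of Horvitz and Thompson \cite{horvitz_thompson}. Secondly, we control all forecasts of the future position together with the position itself. A revision of a future covariance disturbs one forecast by an amount that is governed by other forecasts, so the estimates close.

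We expect that every lacunary sequence has a dilate with discrepancy $(\log N)^{O(1)}/N$. We do not prove this, and in Section \ref{limits} we indicate where the method stops.

\section{Main results}

\subsection{Initial definitions}

The \emph{counting error} of real numbers $y_1,\ldots,y_N$ is
\[\sup_A\big|\#\{n\leq N: y_n \bmod 1\in A\}-N|A|\big|,\]
where $A$ ranges over the arcs of $\mathbb{R}/\mathbb{Z}$. Their \emph{discrepancy} $D_N(y_n)$ is the counting error divided by $N$. The counting error is subadditive under concatenation, and moving every point by at most $\delta$ changes it by at most $2N\delta$.

A sequence $(\lambda_n)$ of positive reals is \emph{lacunary} if $\liminf\lambda_{n+1}/\lambda_n>1$, and has \emph{finite order} if $\log\lambda_n=O(n^A)$ for some $A$. Let $\Lg$ be a finite family of lacunary sequences. By a \emph{term} of $\Lg$ we mean a term of one of its sequences, counted with multiplicity. For $\eta\in(0,1)$ and an integer $k\geq2$, let $\nu_\eta(k)$ be the number of terms $\lambda\leq2^{(1+\eta)k}$ for which there are a term $\lambda'\leq\lambda$ and integers $1\leq h,h'\leq k$ with
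\begin{equation}\label{near}
2^k\leq|h\lambda-h'\lambda'|\leq k2^k.
\end{equation}
We say that $\Lg$ satisfies the \emph{resonance condition with exponent $a$} if
\[\nu_\eta(k)=O((\log k)^a)\qquad\text{for some }\eta\in(0,1).\]
This places no restriction on exact relations $h\lambda=h'\lambda'$, and no lower bound on the non-zero differences.

\subsection{Lacunary sequences}

\begin{thm}\label{mainthm}
Fix $a\geq2$. Consider a countable family of lacunary sequences of finite order, each finite subfamily of which satisfies the resonance condition with exponent $a$. Then the set of $\xi$ such that
\[D_N(\xi\lambda_n)=O\left(\frac{(\log N)^{3a+6}}{N}\right)\]
for every sequence $(\lambda_n)$ in the family has Hausdorff dimension $1$ in every open interval. The implied constant depends on the sequence.
\end{thm}

For a large class of sequences the condition holds automatically. We say that $(\lambda_n)$ has \emph{finite rank} if there are reals $\theta_1,\ldots,\theta_d,A,\beta>0$ such that, for every large $n$, we can find integers $a_1,\ldots,a_d$ with
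\[|a_i|\leq(\log\lambda_n)^A\qquad\text{and}\qquad\Big|\log\lambda_n-\sum_{i=1}^da_i\log\theta_i\Big|\leq\lambda_n^{-\beta}.\]

\begin{thm}\label{rankthm}
Every finite family of lacunary sequences of finite rank satisfies the resonance condition with exponent $2$.
\end{thm}

Geometric progressions have finite order and finite rank, so we obtain the following.

\begin{cor}\label{basecor}
Let $\Theta$ be any countable subset of $(1,\infty)$. The set of $\xi$ such that
\[D_N(\xi\theta^n)=O_\theta\big((\log N)^{12}/N\big)\qquad\text{for all }\theta\in\Theta\]
has Hausdorff dimension $1$ in every open interval.
\end{cor}

By Schmidt's theorem the exponent $12$ cannot be replaced by a number less than $1$. We have not tried to optimise it.

\subsection{Martingales}

Let $\Vg$ be a finite symmetric subset of the unit ball of a finite-dimensional Euclidean space, with $|\Vg|\geq2$, and put $|y|_\Vg:=\max_{v\in\Vg}\ip vy$. We write $\|\cdot\|$ for the Euclidean norm and for the operator norm, and $X\otimes X$ for the operator $y\mapsto\ip XyX$. Theorem \ref{mainthm} is deduced from the next result.

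\begin{thm}\label{mgthm}
Let $X_1,\ldots,X_m$ be martingale differences with values in $\conv\Vg$, with respect to a filtration $(\Fg_t)$ in which $\Fg_0$ is trivial. Put $C_j:=\Eb[X_j\otimes X_j|\Fg_{j-1}]$. Suppose that there is a graph on $\{1,\ldots,m\}$, of maximum degree at most $\Delta\geq1$, such that
\begin{equation}\label{graphcond}
\big\|\Eb[C_j|\Fg_t]-\Eb[C_j|\Fg_{t-1}]\big\|\leq m^{-4}
\end{equation}
whenever $t<j$ and $t$ is not adjacent to $j$. Then, with $s:=\log(2m|\Vg|)$,
\[\Pb\big(|X_1+\cdots+X_n|_\Vg\leq8000\Delta^3s^2\ \text{ for all }n\leq m\big)\geq2^{-m-1}.\]
\end{thm}

In words, each covariance is decided at only a few times, and each time helps to decide only a few covariances. These times may lie arbitrarily far in the past, and the covariances may be degenerate.

\section{Examples}

\begin{ex}
Let $\theta$ be a Liouville number, and let $p/q$ be an extremely good approximation to it. Then $q\theta^{n+1}-p\theta^n=(q\theta-p)\theta^n$ is far smaller than $\theta^n$. The correlation between $q\xi\theta^{n+1}$ and $p\xi\theta^n$ is thus decided by digits of $\xi$ that come long before those which decide either point. However, different values of $n$ use different digits, and this is what the resonance condition asks for.
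\end{ex}

\begin{ex}
If $\lambda_n=c\theta^n+O(\theta_0^n)$ with $c>0$ and $1\leq\theta_0<\theta$, then $(\lambda_n)$ has finite rank. Hence one $\xi$ gives discrepancy $O((\log N)^{12}/N)$ for all integer linear recurrence sequences of this form at once. To these we may add $(3/2)^n$, $\lfloor\pi^n\rfloor$, $e^{n^2}$, and any countably many lacunary sequences of finite order drawn from $\{e^i\pi^j:i,j\geq0\}$.
\end{ex}

\begin{ex}
Suppose that every ratio $\lambda_{n+1}/\lambda_n$ is an integer greater than $1$, as for $\lambda_n=n!$. A non-zero difference in (\ref{near}) is at least $\lambda'$, and is at least $\lambda/2$ if $\lambda'\leq\lambda/2k$. So (\ref{near}) forces $2^k/k\leq\lambda\leq2k^22^k$, and $\nu_\eta(k)=O(\log k)$.
\end{ex}

\begin{ex}\label{perp}
Theorem \ref{mgthm} needs some hypothesis on the covariances. In the plane take $\Vg=\{\pm e_1,\pm e_2\}$, and let $X_j$ have length $1/2$, a fair random sign, and direction perpendicular to $X_1+\cdots+X_{j-1}$. Then $\|X_1+\cdots+X_n\|=\sqrt n/2$ for every outcome.
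\end{ex}

\section{The martingale setup}\label{setup}

In this section and the next we work under the hypotheses of Theorem \ref{mgthm}. We write $t\prec j$ if $t<j$ and $t$ is adjacent to $j$, and we set
\[M:=4000\Delta s^2,\qquad\eps:=\frac1{4\Delta M}.\]
Note that $s\geq1$. Inequalities between symmetric operators are meant in the sense of quadratic forms.

\subsection{Colour classes}

Colour $\{1,\ldots,m\}$ greedily, with at most $\Delta^2+1$ colours, so that vertices at graph distance $1$ or $2$ receive different colours. Each colour class $I$ then has the following property:
\begin{equation}\label{sep}
\text{for every $t$, at most one element of $I$ is equal or adjacent to $t$.}
\end{equation}
We shall balance each class separately. Put
\[Y^I_t:=\sum_{j\in I,\,j\leq t}X_j,\]
so that $\|Y_t^I\|\leq m$.

It is convenient to discard the small increments allowed by (\ref{graphcond}). Define
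\[B_j(t):=\Eb[C_j]+m^{-3}\Id+\sum_{i\prec j,\ i\leq t}\big(\Eb[C_j|\Fg_i]-\Eb[C_j|\Fg_{i-1}]\big).\]
This is a $\Pb$-martingale in $t$ which changes only at times $t\prec j$, and
\begin{equation}\label{Bbound}
\Eb[C_j|\Fg_t]\leq B_j(t)\leq\Eb[C_j|\Fg_t]+2m^{-3}\Id.
\end{equation}

\subsection{A change of measure}

\begin{defn}
For $j=1,\ldots,m$ in turn, with $I$ the class containing $j$, set
\[\rho_j(t):=\prod_{i\prec j,\ i\leq t}\frac1{1+\phi_i},\qquad\phi_j:=-\eps\rho_j(j-1)\ip{Y^I_{j-1}}{X_j}\ind_{\{|Y^I_{j-1}|_\Vg\leq M\}}.\]
Then define
\[\frac{d\Qb}{d\Pb}:=\prod_{j=1}^m(1+\phi_j)\qquad\text{and}\qquad\Gamma_j(t):=\rho_j(t)B_j(t).\]
\end{defn}

If $|\phi_i|\leq1/2\Delta$ for all $i<j$, then $\rho_j(t)\in[1/2,2]$. Since $X_j\in\conv\Vg$, it follows that $|\phi_j|\leq2\eps M=1/2\Delta$. By induction these bounds hold for all $j$. Also $\Eb[\phi_j|\Fg_{j-1}]=0$, so $\Qb$ is a probability measure, and
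\begin{equation}\label{onestep}
\Eq[W|\Fg_{t-1}]=\Eb[(1+\phi_t)W|\Fg_{t-1}]
\end{equation}
for bounded $\Fg_t$-measurable $W$. By (\ref{Bbound}) we have $0\leq\Gamma_j(t)\leq6\,\Id$, and in particular $0\leq\eps\Gamma_j(t)\leq\Id$.

The weights $\rho_j$ are there to give the first assertion of the next lemma.

\begin{lem}\label{driftlem}
For each $j$, the process $\Gamma_j(t)$ is a $\Qb$-martingale which changes only at times $t\prec j$. If $j\in I$, then on the event $\{|Y^I_{j-1}|_\Vg\leq M\}$ we have
\[\big\|\Eq[X_j|\Fg_{j-1}]+\eps\Gamma_j(j-1)Y^I_{j-1}\big\|\leq m^{-2}.\]
\end{lem}

\begin{proof}
Neither $\rho_j$ nor $B_j$ changes at time $t$ unless $t\prec j$. If $t\prec j$ then $(1+\phi_t)\rho_j(t)=\rho_j(t-1)$, so by (\ref{onestep})
\[\Eq[\Gamma_j(t)|\Fg_{t-1}]=\rho_j(t-1)\Eb[B_j(t)|\Fg_{t-1}]=\Gamma_j(t-1).\]
On the stated event, (\ref{onestep}) also gives $\Eq[X_j|\Fg_{j-1}]=-\eps\rho_j(j-1)C_jY^I_{j-1}$. Replacing $C_j$ by $B_j(j-1)$ changes this by at most $4\eps m^{-2}$, by (\ref{Bbound}).
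\end{proof}

\subsection{Forecasts}

Fix a class $I$. For $0\leq i\leq n\leq m$ let
\[T_{i,n}(t):=\prod_{j\in I,\ i<j\leq n}\big(\Id-\eps\Gamma_j(t)\big),\]
with $j$ increasing from left to right. These operators have norm at most $1$. For $v\in\Vg$ and $t\leq n$, define the \emph{forecast}
\[Z^{I,v,n}_t:=\ip{T_{t,n}(t)v}{Y^I_t}.\]
It starts from $0$ and ends at $Z_n^{I,v,n}=\ip v{Y^I_n}$.

Now fix $v$ and $n$ as well. For $j\in I$ with $j\leq n$ put
\[w_j(t):=T_{j,n}(t)v,\qquad q_j(t):=\ip{w_j(t)}{\Gamma_j(t)w_j(t)},\]
and let
\[V^{I,v,n}:=\sum_{j\in I,\ j\leq n}\Big(q_j(j-1)+\frac1\Delta\sum_{t\prec j}q_j(t-1)\Big).\]
This quantity will bound the quadratic variation of the forecast.

\begin{lem}\label{energylem}
We have $\Qb(V^{I,v,n}>12s/\eps)\leq2e^{-3s}$.
\end{lem}

\begin{proof}
By (\ref{sep}) and Lemma \ref{driftlem}, at each time $t$ at most one of the martingales $\Gamma_j$, $j\in I$, can change, and its index is deterministic. Hence $w_j(t)$ is a $\Qb$-martingale, and it never changes at the same time as $\Gamma_j(t)$. Since $q_j$ is linear in $\Gamma_j$ and convex in $w_j$, it is a $\Qb$-submartingale.

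For $0\leq\eps\Gamma\leq\Id$ we have $\|(\Id-\eps\Gamma)w\|^2\leq\|w\|^2-\eps\ip w{\Gamma w}$. Applying this to the successive factors of $T_{0,n}(m)$ gives
\[\sum_{j\in I,\ j\leq n}q_j(m)\leq1/\eps.\]
By (\ref{sep}), for each $t$ there is at most one $j\in I$ with $j\leq n$ such that $t=j$ or $t\prec j$. Put $g_t:=q_j(m)$ in the first case, $g_t:=q_j(m)/\Delta$ in the second, and $g_t:=0$ if there is no such $j$. Then $\sum_tg_t\leq2/\eps$. With $\alpha_t:=\Eq[g_t|\Fg_{t-1}]$, the submartingale property gives $V^{I,v,n}\leq\sum_t\alpha_t$.

We finish with the classical energy inequality (see Garsia \cite{garsia}). For each $t$, the variables $\alpha_1,\ldots,\alpha_t$ are $\Fg_{t-1}$-measurable and $\Eq[\sum_{u\geq t}\alpha_u|\Fg_{t-1}]\leq2/\eps$. Conditioning repeatedly,
\[\Eq\Big[\Big(\sum_t\alpha_t\Big)^k\Big]\leq k!\,\Eq\Big[\sum_{t_1\leq\cdots\leq t_k}\alpha_{t_1}\cdots\alpha_{t_k}\Big]\leq k!\,(2/\eps)^k.\]
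Thus $\Eq[\exp(\eps V^{I,v,n}/4)]\leq2$, and Markov's inequality completes the proof.
\end{proof}

We shall also use Freedman's inequality \cite{freedman}: if $\zeta_t$ are martingale differences with $|\zeta_t|\leq c$, then for $y,b>0$ the probability that $|\zeta_1+\cdots+\zeta_t|\geq y$ for some $t$, while the sum of all the conditional variances is at most $b$, does not exceed
\begin{equation}\label{freed}
2\exp\left(-\frac{y^2}{2(b+cy)}\right).
\end{equation}

\section{Keeping the martingale in a tube}

Let $\sigma$ be the first time $t$ at which $|Z_t^{I,v,n}|>M$ for some class $I$, some $v\in\Vg$ and some $n\geq t$, with $\sigma=\infty$ if there is no such time.

\begin{lem}\label{inclem}
Fix $I$, $v$ and $n$, and write $Z_t=Z_t^{I,v,n}$. There are $\Qb$-martingale differences $\zeta_1,\ldots,\zeta_n$ with $|\zeta_t|\leq6$ and
\[\sum_{t\leq n}\Eq[\zeta_t^2|\Fg_{t-1}]\leq3V^{I,v,n}+1,\]
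such that $|Z_t-Z_{t-1}-\zeta_t|\leq m^{-2}$ on the event $\{\sigma\geq t\}$.
\end{lem}

\begin{proof}
The event $\{\sigma\geq t\}$ belongs to $\Fg_{t-1}$. We set $\zeta_t=0$ off this event, and work on it from now on. Write $Y=Y^I$. There are three cases.

Suppose first that $t\in I$. By (\ref{sep}), no $\Gamma_j$ with $j\in I$ changes at time $t$. So with $w:=w_t(t-1)$,
\[Z_t-Z_{t-1}=\ip w{X_t+\eps\Gamma_t(t-1)Y_{t-1}}.\]
We have $|Y_{t-1}|_\Vg\leq M$, because $\ip{v'}{Y_{t-1}}=Z_{t-1}^{I,v',t-1}$ for each $v'\in\Vg$. By Lemma \ref{driftlem} we may therefore take
\[\zeta_t:=\ip w{X_t-\Eq[X_t|\Fg_{t-1}]}.\]
Then $|\zeta_t|\leq2$, and by (\ref{Bbound}) and (\ref{onestep})
\[\Eq[\zeta_t^2|\Fg_{t-1}]\leq\tfrac32\ip w{C_tw}\leq3q_t(t-1).\]

Suppose next that $t\prec j$ for some $j\in I$ with $j\leq n$. By (\ref{sep}), this $j$ is unique and $t\notin I$. Thus $Y_t=Y_{t-1}$, and the only factor of the forecast that changes is the one containing $\Gamma_j$. Put
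\[w:=w_j(t-1),\qquad y:=T_{t,j-1}(t-1)^*\,Y_{t-1},\qquad\chi:=\eps\ip{\Gamma_j(t)w}y.\]
The vectors $w$ and $y$ are $\Fg_{t-1}$-measurable, so by Lemma \ref{driftlem}
\[Z_t-Z_{t-1}=-\eps\ip{(\Gamma_j(t)-\Gamma_j(t-1))w}y=\Eq[\chi|\Fg_{t-1}]-\chi=:\zeta_t.\]
The key observation is that $\ip{v'}y=Z_{t-1}^{I,v',j-1}$ for each $v'\in\Vg$. Hence $|y|_\Vg\leq M$, and so $|\ip{X_j}y|\leq M$. Using (\ref{Bbound}), the bound $\|y\|\leq m$ and the Cauchy--Schwarz inequality,
\begin{align*}
|\ip{B_j(t)w}y|&\leq\big|\Eb[\ip w{X_j}\ip{X_j}y\,|\,\Fg_t]\big|+2m^{-2}\\
&\leq M\ip w{B_j(t)w}^{1/2}+2m^{-2}.
\end{align*}
Since $\rho_j(t)\in[1/2,2]$ and $\eps M=1/4\Delta$, we deduce that
\[\chi^2\leq8\eps^2M^2\ip w{B_j(t)w}+32\eps^2m^{-4}\leq\Delta^{-2}\ip w{\Gamma_j(t)w}+m^{-4}.\]
In particular $\chi^2\leq7$, so $|\zeta_t|\leq6$, and
\[\Eq[\zeta_t^2|\Fg_{t-1}]\leq\Delta^{-2}q_j(t-1)+m^{-4}.\]

In the remaining case $Z_t=Z_{t-1}$ and we take $\zeta_t=0$. Summing over $t$ gives the result.
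\end{proof}

\begin{proof}[Proof of Theorem \ref{mgthm}]
Apply (\ref{freed}) to the differences in Lemma \ref{inclem}, with $c=6$, $y=M-1$ and $b=36s/\eps+1=144\Delta Ms+1$. Here
\[\frac{y^2}{2(b+6y)}\geq\frac{M^2/4}{302\Delta Ms}\geq3s.\]
Together with Lemma \ref{energylem}, this shows that for each triple $(I,v,n)$ the partial sums of the $\zeta_t$ all lie in $(-M+1,M-1)$, except with $\Qb$-probability at most $4e^{-3s}$. There are at most $m^2|\Vg|$ triples. So with $\Qb$-probability at least $1/2$ there is no exception.

On this event, if $\sigma$ were finite, Lemma \ref{inclem} would give $|Z_\sigma^{I,v,n}|\leq M$ for all triples with $n\geq\sigma$, contrary to the definition of $\sigma$. Hence $\sigma=\infty$, and $|Y_n^I|_\Vg\leq M$ for all $I$ and $n$. Summing over the classes,
\[|X_1+\cdots+X_n|_\Vg\leq(\Delta^2+1)M\leq8000\Delta^3s^2.\]
Finally $d\Qb/d\Pb\leq2^m$, so the event has $\Pb$-probability at least $2^{-m-1}$.
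\end{proof}

\section{From martingales to discrepancy}

Throughout this section dyadic intervals are closed, and $e(y):=e^{2\pi iy}$. We first treat the terms in a single range of scales.

\begin{prop}\label{stageprop}
Let $\Lg$ be a finite family of lacunary sequences with $\nu_\eta(k)=O((\log k)^a)$, where $a\geq2$. There are $C\geq1$ and $L_0$ with the following property. Let $L\geq L_0$ be an integer and put $L':=\lfloor(1+\eta/2)L\rfloor$. Then every dyadic interval $J$ of length $2^{-L}$ contains at least
\[2^{(1-1/\log L)(L'-L)}\]
dyadic intervals $J'$ of length $2^{-L'}$ such that, for all $\xi\in J'$, all $(\lambda_n)\in\Lg$ and all $\mu\leq2^{L'}$, the points $\xi\lambda_n$ with $2^L<\lambda_n\leq\mu$ have counting error at most $C(\log L)^{3a+4}$.
\end{prop}

Until this is proved, $L$ is large and implied constants may depend on $\Lg$, $\eta$ and $a$. We put
\[K:=\log L,\quad\ell:=\lceil10\log_2L\rceil,\quad H:=\lfloor L/2\rfloor,\quad m:=\lceil(L'-L)/\ell\rceil+1.\]
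Let $\Lambda$ be the collection of terms in $[2^{L+2\ell},2^{L'-\ell}]$. It has $O(L)$ elements, and omits only $O(K)$ of the terms in $(2^L,2^{L'}]$.

\subsection{The martingale of Weyl sums}

Let $x_0$ be the left endpoint of $J$. Take independent uniform variables $U_1,\ldots,U_m$ on $[0,1]$, with natural filtration $(\Fg_t)$, and set
\[\delta_t:=2^{-L-1-(t-1)\ell},\qquad x_t:=x_0+\sum_{i\leq t}\delta_iU_i,\qquad x:=x_m.\]
Then $x\in J$, and $x$ has a density bounded by $2^{L+1}$. For a random variable $W$ write $d_tW:=\Eb[W|\Fg_t]-\Eb[W|\Fg_{t-1}]$. With $\psi(u):=\Eb[e(uU_1)]$, we have for real $\omega$ and $t\leq n$
\begin{equation}\label{dformula}
d_te(\omega x_n)=e(\omega x_{t-1})\big(e(\omega\delta_tU_t)-\psi(\omega\delta_t)\big)\prod_{t<i\leq n}\psi(\omega\delta_i).
\end{equation}
Call $\omega$ \emph{active at $t$} if $2^{-\ell}\leq|\omega|\delta_t\leq2^{2\ell}$. We have $|\psi(u)|\leq\min(1,1/|u|)$ and $|e(uU_t)-\psi(u)|\leq\min(2,2\pi|u|)$. Hence, provided that $t<n$ or $|\omega|\delta_t\leq1$,
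\begin{equation}\label{inactive}
|d_te(\omega x_n)|\leq2\pi L^{-10}\qquad\text{if $\omega$ is not active at $t$.}
\end{equation}

By a \emph{frequency} we mean a number $\pm h\lambda$ with $\lambda\in\Lambda$ and $1\leq h\leq H$. Every frequency $\omega$ satisfies $|\omega|\delta_m\leq1$, so (\ref{inactive}) applies to $e(\omega x)$ for all $t\leq m$. Also $|\Eb[e(\omega x)]|\leq1/(|\omega|\delta_1)\leq L^{-10}$. We call a term $\lambda$ \emph{live at $t$} if one of its frequencies is active at $t$. Each term is live at no more than five times, and $O(K)$ terms are live at each time.

We work in $\mathbb{C}^{\Lg\times\{1,\ldots,H\}}$, with the real inner product $\ip uv=\operatorname{Re}\sum\bar u_iv_i$. For a sequence $r\in\Lg$, let $u_r(y)$ be the vector whose $(r,h)$ coordinate is $e(hy)/\sqrt h$ for $h\leq H$, and whose other coordinates vanish. Its norm is $O(\sqrt K)$. Writing $r(\lambda)$ for the sequence to which $\lambda$ belongs, define
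\[F_\mu:=\sum_{\lambda\in\Lambda,\ \lambda\leq\mu}u_{r(\lambda)}(\lambda x),\qquad X_j:=d_jF_\infty.\]

\begin{lem}\label{prefixlem}
For each $\mu>0$ there is $n\leq m$ with $\|F_\mu-(X_1+\cdots+X_n)\|=O(K^{3/2})$.
\end{lem}

\begin{proof}
Let $n$ be the number of $t\leq m$ with $\mu\delta_t\geq1$. A term $\lambda\leq2^{-3\ell}\mu$ is not live after time $n$, and a term $\lambda>2^{3\ell}\mu$ is not live up to time $n$. By (\ref{inactive}) and the bound on $\Eb[e(\omega x)]$, such terms together contribute $O(1)$ to the difference. There are $O(K)$ other terms, and each contributes $O(\sqrt K)$.
\end{proof}

The resonance condition enters only through the next lemma.

\begin{lem}\label{graphlem}
The differences $X_1,\ldots,X_m$ satisfy \emph{(\ref{graphcond})} for a graph of maximum degree $O(K^a)$.
\end{lem}

\begin{proof}
Join $t<j$ if $j-t\leq3$, or if there are frequencies $\omega,\omega'$, both active at $j$, such that $\omega+\omega'$ is active at $t$.

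In real coordinates, $C_j$ is a sum over the $O(L^4)$ pairs of frequencies of fixed matrices of norm $O(1)$ multiplied by
\[\Eb[d_je(\omega x)\,d_je(\omega'x)\,|\,\Fg_{j-1}].\]
By (\ref{dformula}), this equals $c\,e((\omega+\omega')x_{j-1})$ for a constant $c$ with $|c|\leq4$. By (\ref{inactive}), $c=O(L^{-10})$ unless both frequencies are active at $j$. Suppose that $t<j$ are not joined and that both frequencies are active at $j$. Then $t<j-1$ and $\omega+\omega'$ is not active at $t$, so (\ref{inactive}) applies to $e((\omega+\omega')x_{j-1})$. Altogether $\|d_tC_j\|=O(L^{-6})$, which gives (\ref{graphcond}) since $m\leq L$.

It remains to count the edges with $t\leq j-4$. For such an edge,
\[|\omega+\omega'|\leq2^{2\ell}/\delta_t\leq2^{-2\ell}/\delta_j\leq L^{-10}|\omega|.\]
So $\omega$ and $\omega'$ have opposite signs, and $|\omega+\omega'|=|h\lambda-h'\lambda'|$ for terms $\lambda'\leq\lambda$ that are live at $j$.

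Fix $j$. There are $O(K^2)$ possible pairs $(\lambda,\lambda')$. For each pair, $h/h'$ is within a factor $1+O(L^{-10})$ of $\lambda'/\lambda$, and this determines the value of $h/h'$ because $h,h'\leq L$. The possible differences are therefore multiples, by integers at most $H$, of one number, and between them they are active at no more than five times. Thus $j$ has $O(K^2)$ earlier neighbours.

Now fix $t$. The positive numbers active at $t$ are covered by $O(1)$ intervals $[2^k,k2^k]$ with $L-\ell\leq k\leq3L$. For these $k$ we have $H\leq k$ and $L'\leq(1+\eta)k$, so $\lambda$ is counted by one of the corresponding $\nu_\eta(k)$. There are thus $O(K^a)$ possibilities for $\lambda$, and each is live at no more than five times $j$.
\end{proof}

\subsection{Counting points in arcs}

We use Selberg's polynomials \cite[Chapter 1]{montgomery}: for each arc $A$ there are real trigonometric polynomials $f^\pm$ of degree at most $H$ with $f^-\leq\ind_A\leq f^+$ and $\int_0^1|f^\pm-\ind_A|=1/(H+1)$. It follows that $|\widehat{f^\pm}(h)|\leq2/h$ for $1\leq h\leq H$. Hence for each $r\in\Lg$ there are vectors $z^\pm_{r,A}$, of norm $O(\sqrt K)$, such that $\ip{z^\pm_{r,A}}{u_{r'}(y)}=0$ for $r'\neq r$ and
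\[\ip{z^\pm_{r,A}}{u_r(y)}=f^\pm(y)-\int_0^1f^\pm.\]

\begin{proof}[Proof of Proposition \ref{stageprop}]
Let $\Vg$ consist of the following vectors, normalised when non-zero, and their negatives:
\begin{itemize}
\item the real coordinate vectors;
\item the vectors $u_r(i/L^2)$ for $r\in\Lg$ and $0\leq i<L^2$;
\item the vectors $z^\pm_{r,A}$ for $r\in\Lg$ and $A=[0,i/H)$, $1\leq i<H$.
\end{itemize}
Then $|\Vg|=O(L^2)$. Every $u_r(y)$ is within $\ell^1$-distance $O(1)$ of some $u_r(i/L^2)$, and so lies in $O(\sqrt K)\conv\Vg$. The terms that are not live at $j$ contribute $O(1)$ to the $\ell^1$-norm of $X_j$, by (\ref{inactive}). Hence $X_j\in b\conv\Vg$ for all $j$, for some $b$ with $1\leq b=O(K^{3/2})$.

By Lemma \ref{graphlem} we may apply Theorem \ref{mgthm} to the differences $X_j/b$, with $\Delta=O(K^a)$ and $s=O(K)$. Using Lemma \ref{prefixlem}, we find that with probability at least $2^{-m-1}$,
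\[|\ip{z^\pm_{r,A}}{F_\mu}|=O(\sqrt K\,b\,\Delta^3s^2)=O(K^{3a+4})\]
for all $\mu$, all $r$ and all the arcs $A$ listed above. Passing from $f^\pm$ to $\ind_A$, and from these arcs to arbitrary ones, costs a constant factor and an additive $O(|\Lambda|/H)=O(1)$. So for every $r$ and $\mu$, the points $x\lambda$ with $\lambda\in\Lambda$, $r(\lambda)=r$ and $\lambda\leq\mu$ have counting error $O(K^{3a+4})$.

The set of $x\in J$ with this property has Lebesgue measure at least $2^{-L-m-2}$. It therefore meets at least $2^{L'-L-m-2}$ dyadic subintervals $J'$ of $J$ of length $2^{-L'}$, and $m+2\leq(L'-L)/\log L$ for large $L$. Moving $x$ within $J'$ moves each point $x\lambda$ by at most $2^{-\ell}$, which changes the counting error by $O(1)$. Restoring the terms omitted from $\Lambda$ changes it by $O(K)$.
\end{proof}

\subsection{Passing to all scales}

\begin{proof}[Proof of Theorem \ref{mainthm}]
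Enumerate the family, and let $\Lg_R$ consist of its first $R$ members (or of all of them, if there are fewer). Let $\eta_R$, $C_R$ and $L_0(R)$ be the constants in Proposition \ref{stageprop} for $\Lg_R$. Choose a non-decreasing function $R(L)\to\infty$ that grows so slowly that, for all large $L$,
\[L\geq L_0(R(L))\qquad\text{and}\qquad C_{R(L)}\leq\eta_{R(L)}\log L.\]
Take $L_1$ large, and a dyadic interval of length $2^{-L_1}$ inside the given open interval. Write $\eta(i):=\eta_{R(L_i)}$ and set $L_{i+1}:=\lfloor(1+\eta(i)/2)L_i\rfloor$. Since $\eta(i)\geq1/\log L_i$, we have
\[(1+\eta(i)/4)L_i\leq L_{i+1}\leq2L_i,\qquad\text{and so}\qquad\sum_{i'\leq i}\eta(i')=O(\log L_i).\]
At stage $i$, apply Proposition \ref{stageprop} for $\Lg_{R(L_i)}$ to each interval of length $2^{-L_i}$ kept so far, and keep the subintervals that it provides. Let $E$ be the compact set of points that are kept at every stage.

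Take $\xi\in E$ and a sequence $(\lambda_n)$ of the family. The sequence is treated at all but finitely many stages. If $N$ is large and $2^{L_i}<\lambda_N\leq2^{L_{i+1}}$, then subadditivity gives
\[ND_N(\xi\lambda_n)\leq O(1)+\sum_{i'\leq i}\eta(i')(\log L_{i'})^{3a+5}=O\big((\log L_i)^{3a+6}\big).\]
As the sequence has finite order, $\log L_i=O(\log N)$. This is the required bound.

To find the dimension of $E$, put a probability measure on it by dividing the mass of each interval equally among the subintervals kept. A kept interval of length $2^{-L_{i+1}}$ receives mass at most
\[\prod_{i'\leq i}2^{-(1-1/\log L_{i'})(L_{i'+1}-L_{i'})}=2^{-L_{i+1}+o(L_{i+1})}.\]
If $L_i\leq g<L_{i+1}$, an interval of length $2^{-g}$ meets at most $2^{L_{i+1}-g}+2$ of these. Since $L_{i+1}\leq2g$, its mass is at most $2^{-g+o(g)}$. The mass distribution principle \cite[Chapter 4]{falconer} shows that $E$ has Hausdorff dimension $1$.
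\end{proof}

\section{Sequences of finite rank}

If many terms satisfy (\ref{near}) for the same $k$, then the corresponding relative errors have many different sizes. A pigeonhole argument shows that finite rank leaves no room for this.

\begin{proof}[Proof of Theorem \ref{rankthm}]
By pooling the numbers $\theta_i$, we may suppose that the same $\theta_1,\ldots,\theta_d$, $A$ and $\beta<1$ serve for all the sequences. Put $\eta:=\beta/2$ and $\vartheta:=(\log\theta_i)_{i\leq d}$. Let $k$ be large, and set $K:=\log k$ and $n:=\lceil BK\rceil$, where $B$ is a large constant.

Every term counted by $\nu_\eta(k)$ is at least $2^k/k$, so only $O(K^2)$ of them lie below $2^ke^{2BK^2}$. We claim that the others do not contain $n$ terms $\mu_1<\cdots<\mu_n$ with $\mu_{i+1}\geq16k^2\mu_i$. Given this, they are covered by $n$ intervals of the form $[y,16k^2y)$. Each such interval contains $O(K)$ terms, and the theorem follows.

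Suppose that the claim fails. Let $h_i$, $h_i'$ and $\mu_i'$ witness (\ref{near}) for $\mu_i$, and put $\gamma_i:=\log(h_i\mu_i/h_i'\mu_i')$. Then $\mu_i'\geq\mu_i/2k\geq2^k$ and
\[\frac{2^k}{2k\mu_i}\leq|\gamma_i|\leq\frac{2k\,2^k}{\mu_i},\]
so $|\gamma_{i+1}|\leq|\gamma_i|/4$. Thus for any $c_1,\ldots,c_n\in\{-1,0,1\}$, not all zero,
\begin{equation}\label{gap}
\frac{2^{-\eta k}}{3k}\leq\Big|\sum_ic_i\gamma_i\Big|\leq3ke^{-2BK^2}.
\end{equation}

On the other hand, finite rank gives vectors $\mathbf a_i\in\mathbb{Z}^d$, with entries of size at most $2(2k)^A$, such that
\[\gamma_i=\log(h_i/h_i')+\mathbf a_i\cdot\vartheta+O(2^{-\beta k}).\]
The $2^n$ subset sums of the $\mathbf a_i$ take at most $(5n(2k)^A)^d$ values. If $B$ is large enough in terms of $A$ and $d$, two of them coincide. We may therefore choose the $c_i$ so that $\sum c_i\mathbf a_i=0$. Then
\[\sum_ic_i\gamma_i=\log(p/q)+O(n2^{-\beta k})\]
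for positive integers $p,q\leq k^n$. If $p=q$, this contradicts the lower bound in (\ref{gap}), since $\eta<\beta$. If $p\neq q$ then $|\log(p/q)|\geq k^{-n}\geq e^{-BK^2-K}$, which contradicts the upper bound.
\end{proof}

\section{Beyond the resonance condition}\label{limits}

The proof of Lemma \ref{graphlem} shows that half of the hypothesis of Theorem \ref{mgthm} holds for every finite family of lacunary sequences: each covariance is decided at only $O(K^2)$ times. The other half, that each time affects only a few covariances, is where we need the resonance condition. Not every lacunary sequence satisfies that condition.

\begin{ex}
Let $\lambda_n=2^n+2^{\lfloor\sqrt n\rfloor^2-2}$. For $p^2\leq n<p^2+2p$ we have $2\lambda_n-\lambda_{n+1}=2^{p^2-2}$. So for every $\eta$ we have $\nu_\eta(k)\geq\sqrt k$ infinitely often.
\end{ex}

When many covariances are revised at the same time, their effects on a forecast may add up with the same sign, and Lemma \ref{inclem} gives no control over the sum. Example \ref{perp} shows that some structure must be used to exclude this, and we have not found a substitute for the degree bound that works for all lacunary sequences. The general case therefore remains open. So does the best power of the logarithm in Corollary \ref{basecor}, which for integer bases is the subject of the questions of Korobov and Bugeaud recorded in \cite{abss}.

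\begin{thebibliography}{99}

\bibitem{abss}
C.~Aistleitner, V.~Becher, A.-M.~Scheerer and T.~Slaman.
On the construction of absolutely normal numbers.
\emph{Acta Arith.}, 180:333--346, 2017.

\bibitem{alvarez_becher}
N.~Alvarez and V.~Becher.
M.~Levin's construction of absolutely normal numbers with very low discrepancy.
\emph{Math. Comp.}, 86:2927--2946, 2017.

\bibitem{als}
R.~Alweiss, Y.P.~Liu and M.~Sawhney.
Discrepancy minimization via a self-balancing walk.
In \emph{Proceedings of the 53rd ACM Symposium on Theory of Computing}, 2021. arXiv:2006.14009.

\bibitem{falconer}
K.~Falconer.
\emph{Fractal Geometry: Mathematical Foundations and Applications}.
Wiley, 1990.

\bibitem{freedman}
D.A.~Freedman.
On tail probabilities for martingales.
\emph{Ann. Probab.}, 3:100--118, 1975.

\bibitem{fukuyama}
K.~Fukuyama.
The law of the iterated logarithm for discrepancies of $\{\theta^nx\}$.
\emph{Acta Math. Hungar.}, 118:155--170, 2008.

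\bibitem{garsia}
A.M.~Garsia.
\emph{Martingale Inequalities: Seminar Notes on Recent Progress}.
Benjamin, 1973.

\bibitem{horvitz_thompson}
D.G.~Horvitz and D.J.~Thompson.
A generalization of sampling without replacement from a finite universe.
\emph{J. Amer. Statist. Assoc.}, 47:663--685, 1952.

\bibitem{korobov}
N.M.~Korobov.
Numbers with bounded quotient and their applications to questions of Diophantine approximation.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 19:361--380, 1955.

\bibitem{levin75}
M.B.~Levin.
On the uniform distribution of the sequence $\{\alpha\lambda^x\}$.
\emph{Math. USSR-Sb.}, 27:183--197, 1975.

\bibitem{levin79}
M.B.~Levin.
Absolutely normal numbers.
\emph{Vestnik Moskov. Univ. Ser. I Mat. Mekh.}, no.~1, 31--37, 1979.

\bibitem{levin99}
M.B.~Levin.
On the discrepancy estimate of normal numbers.
\emph{Acta Arith.}, 88:99--111, 1999.

\bibitem{montgomery}
H.L.~Montgomery.
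\emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}.
American Mathematical Society, 1994.

\bibitem{philipp}
W.~Philipp.
Limit theorems for lacunary series and uniform distribution mod 1.
\emph{Acta Arith.}, 26:241--251, 1975.

\bibitem{schmidt}
W.M.~Schmidt.
Irregularities of distribution, VII.
\emph{Acta Arith.}, 21:45--50, 1972.

\bibitem{spencer}
J.~Spencer.
Balancing games.
\emph{J. Combin. Theory Ser. B}, 23:68--74, 1977.

\end{thebibliography}

\end{document}
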